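# Optimal regularity for polyharmonic problems on convex domains, with an application to conforming virtual elements

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, on every bounded convex domain of $\mathbb R^n$, the solution of the Dirichlet problem for $(-\Delta)^p$ belongs to $H^{p+1}$ whenever the load belongs to $H^{1-p}$. This holds for all $p\ge1$ and $n\ge2$, the constant depends only on $p$ and $n$, and the exponent $p+1$ cannot be raised. We also prove that solutions of the triharmonic problem have bounded third derivatives on all convex domains of dimension three and four. As an application, conforming virtual elements converge at the optimal rate in $H^{p-1}$ on convex polytopes, with no regularity assumption on the dual problem.

## 1. Introduction

Conforming discretizations of $(-\Delta)^p$ now exist for every $p$. Antonietti, Manzini and Verani [4] analyzed virtual elements on polygonal meshes, Chen, Huang and Wei [8] extended these elements to every dimension, and Hu, Lin and Wu [12] constructed simplicial finite elements. To obtain a convergence rate from the data, or any improved rate by duality, one needs the solution to be smoother than $H^p$. The 2018 preprint [4] uses $H^{2p}$ regularity on convex polygons, which fails for $p\ge2$ (Remark 3.7). The later paper [5] describes regularity on nonsmooth domains as an open issue.

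For $p=1$ the theory is classical. Kadlec [13] proved $H^2$ regularity on all convex domains, and Adolfsson [1] extended it to Lipschitz domains with uniform exterior balls. The $W^{2,q}$ estimates for $1<q\le2$ are due to Adolfsson [2] and Fromm [10]. For $p=2$, $H^3$ regularity on convex polygons [6, 11] is the basis of the virtual element estimates in [9].

For general $p$, a Lipschitz domain allows a gain of about half a derivative; see Pipher and Verchota [22]. Corner theory [17, 21] treats a fixed polygon or polyhedron, with constants that depend on it. Boundedness of $\nabla^pu$ on convex domains was proved by Kozlov and Maz'ya [15] for $n=2$, and by Mayboroda and Maz'ya [20] for $p=2$. On general domains of high dimension, $u$ itself can be unbounded [18].

Our main result extends Kadlec's theorem to every order and dimension, uniformly over all convex domains. For $p\ge3$ we know of no earlier estimate of this kind on general convex domains. We also extend the theorem of [1] to all $p$, and that of [2, 10] to all $p$ when $n\le4$. Finally, we prove what appear to be the first pointwise bounds for $\nabla^pu$ on general convex domains with both $p\ge3$ and $n\ge3$.

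The main difficulty is that the estimate has no margin. Near an edge whose angle tends to $\pi$, the solution is only just in $H^{p+1}$, and such edges may be dense in the boundary. We show that, where the boundary is nearly flat, the solution decays across scales at a rate given by the curvature. This decay exactly compensates for the edges. The rest of the boundary is handled by compactness.

Several ingredients have known antecedents:

- The sign and monotonicity arguments for the operator pencil follow [14] and [17, Ch. 7]. We claim no novelty for parts (a) and (b) of Lemma 3.5.
- Lemma 3.8 is a discrete, inhomogeneous form of the asymptotic formula of Kozlov and Maz'ya [16].
- Lemma 3.1 is a blow-up argument in the style of Simon [23].
- The flatness scale is modeled on the regularity scale of Cheeger and Naber [7].

Section 2 states the problem and the regularity theorems, and Section 3 proves them. Section 4 derives the error estimates. Section 5 contains concluding remarks.

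*Notation and technicalities.* We write $\nabla^jv$ for the tensor of derivatives of order $j$, $\|\cdot\|_D$ for the $L^2(D)$ norm, and $|v|_j=\|\nabla^jv\|_\Omega$. The ball $B_r(x)$ is open, $B_r=B_r(0)$, and $x=(x',x_n)$. Convex sets are open. For convex $D$, we identify $H_0^p(D)$ with the functions in $H^p(\mathbb R^n)$ that vanish a.e. outside $D$. We set $\rho(x)=\operatorname{dist}(x,\mathbb R^n\setminus\Omega)$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $p$ and $n$.

## 2. The continuous polyharmonic problem

Let $p\ge1$, $n\ge2$ and $\Omega\subset\mathbb R^n$. The weak form of $(-\Delta)^pu=f$ with homogeneous Dirichlet conditions is to find $u\in H_0^p(\Omega)$ such that

$$a(u,v):=\int_\Omega\nabla^pu:\nabla^pv\,dx=\langle f,v\rangle\qquad\forall v\in H_0^p(\Omega).\tag{2.1}$$

Let $\|f\|_{1-p}=\sup_v\langle f,v\rangle/|v|_{p-1}$. This norm is finite exactly when

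$$\langle f,v\rangle=\int_\Omega G:\nabla^{p-1}v\,dx\tag{2.2}$$

for some tensor field $G\in L^2(\Omega)$, and it equals the least value of $\|G\|_\Omega$.

**Theorem 2.1.** *Let $\Omega\subset\mathbb R^n$ be a bounded convex domain and $f\in H^{1-p}(\Omega)$. Then the solution of (2.1) belongs to $H^{p+1}(\Omega)$, and*

$$|u|_{p+1}\le C(p,n)\,\|f\|_{1-p}.\tag{2.3}$$

**Theorem 2.2.** *Let $\Omega$ be a bounded domain, and let $u$ solve (2.1)–(2.2).*

*(a) If $\Omega$ is Lipschitz and satisfies a uniform exterior ball condition, then $|u|_{p+1}\le C(p,\Omega)\|f\|_{1-p}$.*

*(b) If $\Omega$ is convex, $n\le4$ and $1<q\le2$, then $\|\nabla^{p+1}u\|_{L^q(\Omega)}\le C(p,q)\|G\|_{L^q(\Omega)}$.*

*(c) If $\Omega$ is convex, $p=3$, $n\le4$ and $q>n$, then $\|\nabla^3u\|_{L^\infty(\Omega)}\le C(q)(\operatorname{diam}\Omega)^{1-n/q}\|G\|_{L^q(\Omega)}$.*

For a convex set $\Omega$ and a ball $B$, let

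$$\mathcal H(\Omega,B)=\{w\in H^p(B):\ w=0\text{ a.e. in }B\setminus\Omega,\ \ \Delta^pw=0\text{ in }B\cap\Omega\}.$$

We use four standard facts, for balls with any center.

**(P1) Poincaré inequality.** If $B_{3r/4}\not\subset\Omega$, then $|B_r\setminus\Omega|\ge cr^n$ by convexity. Hence, for $v\in H^j(B_r)$ vanishing outside $\Omega$ and $i\le j\le p$, we have $\|\nabla^iv\|_{B_r}\le Cr^{j-i}\|\nabla^jv\|_{B_r}$.

**(P2) Caccioppoli inequality.** If $w\in\mathcal H(\Omega,B_{2r})$, then $\|\nabla^pw\|_{B_r}\le Cr^{-p}\|w\|_{B_{2r}}$.

**(P3) Hardy inequality** [19]. For convex $\Omega\ne\mathbb R^n$, we have $\|v/\rho\|_\Omega\le2\|\nabla v\|_\Omega$ on $H_0^1(\Omega)$. Hence $|\langle f,v\rangle|\le2\|\rho G\|_B|v|_p$ on $H_0^p(\Omega\cap B)$. Projecting onto this space, we can write a solution in $B$ as $u=w+u_0$, with

$$w\in\mathcal H(\Omega,B),\qquad\|\nabla^pw\|_B\le\|\nabla^pu\|_B,\qquad\|\nabla^pu_0\|_B\le2\|\rho G\|_B.$$

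**(P4) Interior estimate.** If $B_{2r}\subset\Omega$ and $Q$ is a polynomial of degree at most $p$, then

$$\|\nabla^{p+1}u\|_{B_r}\le C\big(r^{-1}\|\nabla^p(u-Q)\|_{B_{2r}}+\|G\|_{B_{2r}}\big).$$

We write $\Omega_i\to\Omega$ when the indicator functions converge in $L^1_{\rm loc}$. By Blaschke's selection theorem, every sequence of convex sets has a subsequence converging to a convex set $\Omega$, possibly empty. Each compact subset of $\Omega$ then lies in $\Omega_i$ for large $i$. If $\Omega\neq\emptyset$, each compact set disjoint from $\overline\Omega$ is disjoint from $\Omega_i$ for large $i$.

**Lemma 2.3.** *Let $\Omega_i\to\Omega$ be convex sets, and let $w_i\in\mathcal H(\Omega_i,B)$ be bounded in $H^p(B)$. Then a subsequence converges in $H^p_{\rm loc}(B)$ to some $w\in\mathcal H(\Omega,B)$.*

*Proof.* A subsequence converges weakly in $H^p(B)$ and strongly in $H^{p-1}(B)$, and its limit $w$ lies in $\mathcal H(\Omega,B)$. For $0\le\eta\in C_c^\infty(B)$, test the equations for $w_i$ and $w$ with $\eta w_i$ and $\eta w$. All terms containing a derivative of $\eta$ converge, so $\int\eta|\nabla^pw_i|^2\to\int\eta|\nabla^pw|^2$. ∎

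## 3. Regularity analysis

### 3.1. Abstract framework

Let $x$ be a boundary point of a convex set $\Omega$. As $r\to0$, the sets $(\Omega-x)/r$ converge to the tangent cone at $x$. After a rotation, this cone is $\mathcal C\times\mathbb R^k$, where $\mathcal C\subset\mathbb R^{n-k}$ is *pointed*, meaning that its closure contains no line. We call $x$ *singular* if $k\le n-2$. By a theorem of Anderson and Klee [3], the boundary points with a given $k$ form a set of $\sigma$-finite $k$-dimensional Hausdorff measure.

A convex cone $\mathcal K$ has the *Liouville property of order* $\sigma>0$ if $w=0$ is the only function that belongs to $\mathcal H(\mathcal K,B_R)$ for all $R$ and satisfies $\|\nabla^pw\|_{B_R}^2=O(R^\sigma)$ as $R\to\infty$.

A domain is *$\delta$-flat* if, in some Cartesian coordinates, it equals $\{x_n>\varphi(x')\}$ with $\varphi:\mathbb R^{n-1}\to\mathbb R$ convex and $\delta$-Lipschitz.

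We first deduce Theorem 2.1 from two properties, which are verified in Sections 3.2 and 3.3.

**(H1)** If $k\le n-2$ and $\mathcal C\subset\mathbb R^{n-k}$ is a pointed convex cone, then $\mathcal C\times\mathbb R^k$ has the Liouville property of some order $\sigma>k+2$.

**(H2)** There is $\delta=\delta(p,n)>0$ such that (2.3) holds for every solution $u\in H_0^p(\Omega)$ on every $\delta$-flat domain $\Omega$.

Fix this $\delta$. Call a ball $B$ *flat* for $\Omega$ if $\Omega\cap B=\Omega'\cap B$ for some $\delta$-flat $\Omega'$. Balls contained in $\Omega$ or disjoint from it are flat, as are sub-balls of flat balls. Define the *flatness scale*

$$\ell(x)=\sup\{r:\ B_r(x)\text{ is flat}\},$$

with $\ell(x)=0$ if there is no such $r$. Then $\ell\ge\rho$ and $\ell(x)\le\ell(y)+|x-y|$.

Flatness is stable in the following sense.

**(S)** If $\Omega_i\to\Omega\ne\emptyset$ and $x$ is not a singular boundary point of $\Omega$, then some fixed ball centered at $x$ is flat for $\Omega_i$ for all large $i$.

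This is clear if $x\notin\partial\Omega$. Otherwise take $x=0$, with tangent cone $\{x_n>0\}$. For small $s$, the cylinder $\{|x'|\le4s,\ \delta s\le x_n\le4s\}$ lies in $\Omega$, and its reflection in $\{x_n=0\}$ misses $\overline\Omega$. For large $i$, the boundary of $\Omega_i$ between these cylinders is therefore the graph of a convex function bounded by $\delta s$. This function is $\delta$-Lipschitz on $\{|x'|\le s\}$, and the supremum of its supporting affine functions there extends it to $\mathbb R^{n-1}$. So $B_s$ is flat.

**Lemma 3.1.** *Suppose that $\Omega$ is convex and its tangent cone at $x\in\partial\Omega$ has the Liouville property of order $\sigma$. Then*

$$\|\nabla^pw\|_{B_r(x)}^2\le C_{\Omega,x}\,r^\sigma\|\nabla^pw\|_{B_1(x)}^2\qquad\forall\, r\le1,\ \ w\in\mathcal H(\Omega,B_1(x)).$$

*Proof.* Let $\omega(r)$ be the supremum of $r^{-\sigma}\|\nabla^pw\|^2_{B_r(x)}$ over those $w$ with $\|\nabla^pw\|_{B_1(x)}\le1$. Note that $\omega(r)\le r^{-\sigma}$. If $\omega$ is unbounded, there are $r_i\to0$ with $\omega(r_i)\to\infty$ and $\omega\le2\omega(r_i)$ on $[r_i,1]$.

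Choose $w_i$ attaining at least $\omega(r_i)/2$. Let $\tilde w_i$ be the multiple of $w_i(x+r_i\,\cdot)$ with $\|\nabla^p\tilde w_i\|_{B_1}=1$. Then $\|\nabla^p\tilde w_i\|^2_{B_R}\le4R^\sigma$ for $1\le R\le1/r_i$. By (P1) and Lemma 2.3, a subsequence converges to a nonzero solution on the tangent cone with the same growth. This contradicts the Liouville property. ∎

The constant and the exponent in Lemma 3.1 depend on the point. The next lemma recovers uniformity.

**Lemma 3.2.** *Assume (H1). There is $r_*=r_*(p,n)>0$ such that every convex set $\Omega$ admits finitely many balls $B_{r_j}(x_j)$, with $x_j\in\overline{B_1}$ and $r_*\le r_j\le1/4$, for which $\ell\ge r_*$ on $B_1\setminus\bigcup_jB_{r_j}(x_j)$ and*

$$\sum_jr_j^{-2}\|\nabla^pw\|^2_{B_{2r_j}(x_j)}\le\tfrac14\|\nabla^pw\|^2_{B_2}\qquad\forall w\in\mathcal H(\Omega,B_2).\tag{3.1}$$

*Proof.* Suppose that $r_*=1/i$ fails for $\Omega_i$, $i\ge4$. Then $B_{3/2}\not\subset\Omega_i$, since otherwise the empty family would work. Pass to a subsequence with $\Omega_i\to\Omega$.

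Assume first that $\Omega\neq\emptyset$. For $k\le n-2$ and $m\in\mathbb N$, let $Z_{k,m}$ consist of the singular points $x\in\overline{B_1}$ with index $k$ such that

$$r^{-2}\|\nabla^pw\|^2_{B_{2r}(x)}\le m\,r^{k+1/m}\|\nabla^pw\|^2_{B_2}\qquad\forall\, r\le1/4,\ \ w\in\mathcal H(\Omega,B_2).$$

By (H1) and Lemma 3.1, these sets contain all the singular points in $\overline{B_1}$. The $(k+1/m)$-dimensional Hausdorff measure of $Z_{k,m}$ is zero. We can therefore cover $Z_{k,m}$ by balls centered in it, of radii at most $1/4$, with $\sum m\,r_j^{k+1/m}$ as small as we wish. In this way we cover all the singular points by countably many balls for which (3.1) holds on $\Omega$ with $1/8$ in place of $1/4$.

By (S), every other point of $\overline{B_1}$ is the center of a ball whose double is flat for $\Omega_i$ when $i$ is large. Take a finite subcover of $\overline{B_1}$, and retain from it the balls centered at singular points. Outside the retained balls, the flatness scale of $\Omega_i$ is bounded below on $B_1$, uniformly for large $i$.

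If $\Omega=\emptyset$, retain instead any finite cover of $\overline{B_1}$ by balls of radius $1/4$ centered in it. The bound with $1/8$ holds because $\mathcal H(\Omega,B_2)=\{0\}$.

In both cases the retained family must violate (3.1) on $\Omega_i$ for large $i$. Let $w_i$ violate it, with $\|\nabla^pw_i\|_{B_2}=1$. By (P1) and Lemma 2.3 we obtain $w\in\mathcal H(\Omega,B_2)$ with $\|\nabla^pw\|_{B_2}\le1$ for which the left side of (3.1) is at least $1/4$. This contradicts the bound with $1/8$. ∎

**Lemma 3.3.** *Assume (H1). There is $\gamma=\gamma(p,n)>2$ such that, for every convex set $\Omega$,*

$$\int_{\Omega\cap B_r(x)}\ell^{-\gamma}|\nabla^pw|^2\le Cr^{-\gamma}\|\nabla^pw\|^2_{B_{2r}(x)}\qquad\forall w\in\mathcal H(\Omega,B_{2r}(x)).$$

*Proof.* Choose $\gamma>2$ with $r_*^{2-\gamma}\le2$. For $s>0$, let $M(s)$ be the best constant, over all convex $\Omega$ and all $w\in\mathcal H(\Omega,B_2)$, in

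$$\int_{B_1}(\ell+s)^{-\gamma}|\nabla^pw|^2\le M(s)\|\nabla^pw\|^2_{B_2}.$$

Then $M(s)\le s^{-\gamma}$, and $M$ is nonincreasing. By scaling, the integral over a ball $B_{r_j}(x_j)$ from Lemma 3.2 is at most

$$r_j^{-\gamma}M(s/r_j)\|\nabla^pw\|^2_{B_{2r_j}(x_j)}\le2M(s)\,r_j^{-2}\|\nabla^pw\|^2_{B_{2r_j}(x_j)}.$$

Hence $M(s)\le r_*^{-\gamma}+M(s)/2$. Let $s\to0$ and rescale. ∎

**Theorem 3.4.** *Properties (H1) and (H2) imply Theorem 2.1.*

*Proof.* Choose $G$ with $\|G\|_\Omega=\|f\|_{1-p}$, extended by zero. Since $\Omega$ is bounded, $\ell$ is finite and $1$-Lipschitz.

*Step 1: a weighted estimate.* Set $I(r)=\int_{\{\ell<r\}}|\nabla^pu|^2$. Cover $\{\ell<r\}$ by balls of radius $r$ whose centers form a maximal $r$-separated subset of it. The doubled balls lie in $\{\ell<3r\}$ and have bounded overlap. In each doubled ball, write $u=w+u_0$ as in (P3) and apply Lemma 3.3 to $w$. Since $\rho\le\ell$, for $0<\tau<1$ we obtain

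$$I(\tau r)\le C\tau^\gamma I(3r)+C\int_{\{\ell<3r\}}\ell^2|G|^2.$$

The function $J(s)=\int_s^\infty I(r)r^{-3}dr$ is finite and nonincreasing for $s>0$. Integrating the last inequality against $r^{-3}dr$ gives

$$\tau^2J(\tau s)\le C\tau^\gamma J(3s)+C\|G\|_\Omega^2.$$

As $\gamma>2$, a small fixed $\tau$ lets us absorb the first term on the right. Letting $s\to0$, we find

$$\int_\Omega\ell^{-2}|\nabla^pu|^2=2J(0)\le C\|G\|^2_\Omega.\tag{3.2}$$

*Step 2: a local estimate.* We claim that, if $B_{4r}(x)$ is flat, then

$$\|\nabla^{p+1}u\|_{\Omega\cap B_r(x)}\le C\big(r^{-1}\|\nabla^pu\|_{B_{4r}(x)}+\|G\|_{B_{4r}(x)}\big).\tag{3.3}$$

If $B_{3r}(x)\subset\Omega$, this is (P4). Otherwise (P1) applies in $B_{4r}(x)$. Let $\Omega'$ be the associated $\delta$-flat domain, and let $\eta\in C_c^\infty(B_{2r}(x))$ be a standard cutoff equal to $1$ on $B_r(x)$.

For $v\in C_c^\infty(\Omega')$, the difference $a(\eta u,v)-a(u,\eta v)$ is a sum of terms $\int\nabla^l\eta\,\nabla^iu\,\nabla^jv$ with $l\ge1$, $i,j\le p$ and $l+i+j=2p$. Integrating by parts once when $j=p$, we may assume $j\le p-1$. Applying (P1) to $u$ and $v$, we bound $|a(\eta u,v)|$ by the right side of (3.3) times $\|\nabla^{p-1}v\|_{\Omega'}$. Now (H2), applied to $\eta u\in H_0^p(\Omega')$, gives (3.3).

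*Step 3: summation.* By Vitali's lemma, cover $\Omega$ by balls $B_{r_i}(x_i)$ with $x_i\in\Omega$, $r_i=\ell(x_i)/16$, and the balls $B_{r_i/5}(x_i)$ disjoint. On $B_{4r_i}(x_i)$ we have $12r_i\le\ell\le20r_i$. These larger balls are flat and have bounded overlap. Summing the squares of (3.3) and using (3.2) proves (2.3). ∎

### 3.2. Convex cones

In this subsection functions are complex-valued. Let $d\ge2$, let $\mathcal C\subset\mathbb R^d$ be a pointed convex cone, and let $\Sigma$ be its intersection with the unit sphere $\mathbb S$. Then $\overline\Sigma$ lies in an open hemisphere $\mathbb S_+$.

Put $\Lambda=(-\Delta_{\mathbb S}+(d-2)^2/4)^{1/2}$ on the whole sphere. In polar coordinates,

$$(-\Delta)^p\big(r^{p-d/2+z}\psi\big)=r^{-p-d/2+z}P(z)\psi,$$

where, with $m$ running over $1-p,\,3-p,\dots,\,p-1$,

$$P(z)=\prod_m\big(\Lambda^2-(z+m)^2\big)=\prod_m(\Lambda+m+z)(\Lambda+m-z).$$

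For $\psi\in H^p(\mathbb S)$, let $\pi_\psi(z)=\langle P(z)\psi,\psi\rangle$. This is an even polynomial in $z$. For $|\operatorname{Re}z|\le d$, expansion in spherical harmonics gives

$$\operatorname{Re}\pi_\psi(z)\ge\tfrac12\big\langle(\Lambda^2+|z|^2)^p\psi,\psi\big\rangle-C\|\psi\|^2_{\mathbb S}.\tag{3.4}$$

**Lemma 3.5.** *Let $0\ne\psi\in H_0^p(\Sigma)$.*

*(a) For real $z\in[0,d/2]$, the form of $P(z)$ is nonnegative on $H_0^p(\mathbb S_+)$, and $\pi_\psi(z)>0$.*

*(b) $\pi_\psi(z)\neq0$ for $0\le\operatorname{Re}z\le1$.*

*(c) If $p=3$ and $d\in\{3,4\}$, then $\pi_\psi(z)\ne0$ for $0\le\operatorname{Re}z\le d/2$.*

*Proof.* (a) For real $z$, let $e(z)$ be the lowest Dirichlet eigenvalue of $P(z)$ on $\mathbb S_+$. It depends continuously on $z$. The form of $P(0)=\prod_m(\Lambda+m)^2$ is nonnegative, and it vanishes only on finite sums of spherical harmonics. Such a sum cannot vanish on a hemisphere unless it is zero, so $e(0)>0$.

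Suppose that $e(z)=0$ for some $z\in(0,d/2)$. An eigenfunction then gives a nonzero element of $\mathcal H(\mathbb R^d_+,B_1)$ that is homogeneous of degree $p-d/2+z<p$. But elements of this space are smooth up to the flat boundary, and hence are $O(|x|^p)$. This contradiction shows that $e\ge0$ on $[0,d/2]$.

If $\pi_\psi(z)=0$, then $\psi$ minimizes the form on $H_0^p(\mathbb S_+)$. It therefore solves $P(z)\psi=0$ and is analytic in $\mathbb S_+$. Since it vanishes outside $\overline\Sigma$, it is zero, contrary to assumption.

(b) By (a) and conjugation, we may take $z=\alpha+ib$ with $b>0$. If $\alpha=0$, then $P(z)$ is positive definite. If $0<\alpha\le1$ and $\lambda\in\mathbb R$, the number $\prod_m(\lambda+m+z)(\lambda+m-z)$ has argument

$$-\sum_m\int_{\lambda+m-\alpha}^{\lambda+m+\alpha}\frac{b\,dt}{t^2+b^2}.$$

The intervals have disjoint interiors, so this argument lies in $(-\pi,0)$. Expanding $\psi$ in spherical harmonics gives $\operatorname{Im}\pi_\psi(z)<0$.

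(c) We first exclude a zero at $z=d/2+ib$ with $b\ne0$. Normalize $\|\psi\|_{\mathbb S}=1$ and write $\langle T\rangle=\langle T\psi,\psi\rangle$. Set $s=b^2$, $Y=\Lambda^2-d^2/4$, $X=Y+s$ and $W=X-idb$. Then

$$P(z)=W^3-(4d^2-16-16s)W-8(X^2+d^2s).$$

Part (a), for orders $1$ and $2$ at $z=d/2$, shows that $Y\ge0$ on $H_0^1(\mathbb S_+)$ and that

$$\langle Y^2\rangle\ge2\langle Y\rangle+d^2-1.$$

The latter is the hemisphere inequality of [20]. If $\pi_\psi(z)=0$, the imaginary part gives

$$3\langle X^2\rangle=(d^2-16)s+4d^2-16.$$

For $d=3$ this contradicts $\langle X^2\rangle\ge\langle Y^2\rangle\ge8$.

For $d=4$ it gives $16=\langle X^2\rangle\ge15+2(1+s)\langle Y\rangle+s^2$. Hence $s\le1$, $\langle Y\rangle\le(1-s)/2$ and $\langle X\rangle\le1$. The real part now gives

$$\langle Y^3\rangle\le\langle X^3\rangle=(48+32s)\langle X\rangle+128+128s\le336.$$

Both $\psi$ and $Y\psi$ lie in $H_0^1(\mathbb S_+)$. The Cauchy–Schwarz inequality for the form of $Y$ yields $225\le\langle Y^2\rangle^2\le\langle Y\rangle\langle Y^3\rangle\le168$, a contradiction.

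Together with (a), this shows that $\pi_\psi$ has no zeros on the lines $\operatorname{Re}z=\pm d/2$. Its degree is always six. The number of its zeros between these lines is therefore constant on the connected set $H_0^3(\Sigma)\setminus\{0\}$. By (3.4), this number is zero when $\|\Lambda^3\psi\|_{\mathbb S}/\|\psi\|_{\mathbb S}$ is large. ∎

**Lemma 3.6.** *Let $0<\alpha\le d/2$. Suppose that $\pi_\psi(z)\ne0$ for all $0\neq\psi\in H_0^p(\Sigma)$ and $0\le\operatorname{Re}z\le\alpha$. Then, for some $\varepsilon>0$ and all $k\geq0$, the cone $\mathcal C\times\mathbb R^k$ has the Liouville property of order $k+2\alpha+\varepsilon$.*

*Proof.* The operators $P(z):H_0^p(\Sigma)\to H^{-p}(\Sigma)$ differ from one another by compact operators. By (3.4), they have uniformly bounded inverses when $|\operatorname{Re}z|\le d$ and $|z|$ is large. They are thus Fredholm of index zero, and by hypothesis they are injective for $0\le\operatorname{Re}z\le\alpha$. So $P(z)^{-1}$ is holomorphic and bounded on a strip $-\varepsilon\le\operatorname{Re}z\le\alpha+\varepsilon$.

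Let $w$ be a solution with the stated growth, and assume first that $k=0$. The function $v(t,\omega)=e^{(d/2-p)t}w(e^t\omega)$ solves $P(\partial_t)v=0$ in $\mathbb R\times\Sigma$. By (P1), its $H^p$ norm on $(t-1,t)\times\mathbb S$ is at most $C\|\nabla^pw\|_{B_{e^t}}$. It suffices to show that every mollification of $v$ in $t$ vanishes. We may therefore assume that $v$ is smooth with values in $H_0^p(\Sigma)$, with all derivatives $O(1)$ as $t\to-\infty$ and $O(e^{(\alpha+\varepsilon/2)t})$ as $t\to\infty$.

Let $\chi$ be smooth, equal to $1$ for $t<0$ and to $0$ for $t>1$. Then

$$g:=P(\partial_t)(\chi v)=P(\partial_t)\big((\chi-1)v\big)$$

is smooth and compactly supported, with values in $H^{-p}(\Sigma)$. Its transform $\hat g(z)=\int e^{-zt}g\,dt$ is entire and decays rapidly in vertical strips. By Laplace inversion, the integral

$$\frac1{2\pi i}\int_{\operatorname{Re}z=\xi}e^{zt}P(z)^{-1}\hat g(z)\,dz$$

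equals $\chi v$ for $\xi=-\varepsilon$, and equals $(\chi-1)v$ for $\xi=\alpha+\varepsilon$. The two integrals agree by Cauchy's theorem, so $v=0$.

Now let $k\ge1$, and let $y$ be the variable in $\mathbb R^k$. Difference quotients, (P2) and (P1) show that $\partial_{y_j}w$ is again a solution, with

$$\|\nabla^p\partial_{y_j}w\|_{B_R}\le CR^{-1}\|\nabla^pw\|_{B_{2R}}.$$

Hence all $y$-derivatives of $w$ of sufficiently high order vanish. If $w\ne0$, a nonzero $y$-derivative of maximal order is independent of $y$. As a function on $\mathbb R^d$ it has growth order $2\alpha+\varepsilon$, which contradicts the case $k=0$. ∎

Lemmas 3.5(b) and 3.6, with $\alpha=1$, prove **(H1)**.

**Remark 3.7.** The exponent in Theorem 2.1 is optimal, by the classical corner computation. Let $d=2$ and $\Sigma=(0,\omega)$. The values of $z$ at which $P(z)$ has a kernel are the zeros of a determinant that is entire in $z$ and continuous in $\omega$. For $\omega=\pi$, the solution $x_2^p$ gives the zero $z=1$.

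Given $0<\varepsilon<1$, Hurwitz's theorem and Lemma 3.5(b) provide $\omega<\pi$ and a zero with $1<\operatorname{Re}z<1+\varepsilon$. Cutting off $r^{p-1+z}\psi$ gives a solution on a convex polygon with $f\in C^\infty(\overline\Omega)$ and $u\notin C^{p,\varepsilon}(\overline\Omega)$. By Sobolev embedding, $u\notin H^{p+1+\varepsilon}(\Omega)$. The same examples show that Theorem 2.2(b) fails for every $q>2$.

### 3.3. Nearly flat convex domains

Let $\Omega=\{x_n>\varphi(x')\}$ be $\delta$-flat with $\delta$ small. The constants below do not depend on $\delta$.

For $x\in\partial\Omega$, let $\beta(x,r)$ be the diameter of the set of outer unit normals of supporting hyperplanes at points of $\partial\Omega\cap B_{10r}(x)$. It is nondecreasing in $r$, and $\beta\le C\delta\le1$.

Let $\varphi_x\ge0$ be $\varphi$ minus a supporting affine function at $x'$, and let $m(t)$ be the mean of $\varphi_x$ over $\{|y'-x'|=t\}$. The function $m$ is convex and nondecreasing, with $m(0)=0$. We have

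$$\sup_{|y'-x'|<5r}|\nabla\varphi_x|\le C\beta(x,r),\qquad\beta(x,r)\le\frac Cr\sup_{|y'-x'|<20r}\varphi_x\le\frac Cr\,m(30r).\tag{3.5}$$

The first inequality follows from the definition of $\beta$. The second uses convexity, and the third holds because $\varphi_x$ is nonnegative and subharmonic.

Let $\kappa$ be the nonnegative measure $\Delta\varphi$, lifted to $\partial\Omega$. Then

$$c\,\kappa(B_{2r}(x))\le r^{n-2}\beta(x,r)\le C\,\kappa(B_{40r}(x)).\tag{3.6}$$

For the first inequality, test $\Delta\varphi_x$ with a cutoff and use (3.5). For the second, combine (3.5) with

$$m(t)/t\le m'(t-)=Ct^{2-n}\,\Delta\varphi(\{|y'-x'|<t\}).$$

At each $x\in\partial\Omega$ choose a supporting hyperplane, and let $L_x$ be the signed distance from it, positive in $\Omega$. The choice is unique almost everywhere for surface measure. Define

$$E(x,r)=r^{-n/2}\|\nabla^pu\|_{B_r(x)},\qquad F(x,r)=r^{-n/2}\|\rho G\|_{B_r(x)},$$

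$$D(x,r)=r^{-n/2}\min_{\lambda\in\mathbb R}\|\nabla^p(u-\lambda L_x^p)\|_{\Omega\cap B_r(x)}\le E(x,r).$$

**Lemma 3.8.** *There is $\theta=\theta(p,n)\in(0,1/120]$ such that the following holds for small $\delta$. Let $x\in\partial\Omega$, and let $u\in H^p(B_R(x))$ vanish outside $\Omega$ and solve the equation with load (2.2) in $\Omega\cap B_R(x)$. There are numbers $A(x,r)$, depending only on $u|_{B_r(x)}$, such that for $r\le R$*

$$D(x,\theta r)\le\tfrac12\theta^{1/2}D+C(\beta E+F),\tag{3.7}$$

$$|A|\le CE,\qquad E\le C(|A|+D),\tag{3.8}$$

$$|A(x,\theta r)-(1-b)A|\le C(F+\beta D+\beta^2E),\qquad\text{where }\ c\,\beta(x,\theta r)\le b\le1.\tag{3.9}$$

*Quantities without arguments are evaluated at $(x,r)$.*

*Proof.* After a rigid motion and a dilation, we may assume $x=0$, $r=1$ and $L_x=x_n$. Then $\Omega$ is $C\delta$-flat in these coordinates, with $\varphi\ge0=\varphi(0)$, and (3.5) holds with $\varphi_x=\varphi$.

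*Step 1: a corrector.* Regularize $\varphi(x')$ with a Whitney partition of unity in $\Omega$. By (3.5), we obtain a smooth $\Phi$ such that, in $\Omega\cap B_1$,

$$|\Phi-\varphi|\le C\beta\rho,\qquad|\nabla^l\Phi|\le C\beta\rho^{1-l}\quad(1\le l\le p).$$

Set $\Psi=(x_n-\Phi)^p$ in $\Omega$ and $\Psi=0$ elsewhere. Since $|x_n-\Phi|\le C\rho$, the product rule gives $\Psi\in W^{p,\infty}(B_1)$ and

$$|\nabla^l(\Psi-x_n^p)|\le C\beta\quad\text{in }\Omega\cap B_1,\qquad0\le l\le p.\tag{3.10}$$

Let $\lambda$ attain the minimum in $D$, and put $\tilde u=u-\lambda\Psi$. Then $|\lambda|\le CE$ and $\|\nabla^p\tilde u\|_{B_1}\le D+C\beta E$.

*Step 2: proof of (3.7).* For $v\in H_0^p(\Omega\cap B_1)$ we have $a(x_n^p,v)=0$. So (P3) and (3.10) give $|a(\tilde u,v)|\le C(F+\beta E)|v|_p$. Hence $\tilde u=w+u_0$, with

$$w\in\mathcal H(\Omega,B_1),\qquad\|\nabla^pw\|_{B_1}\le D+C\beta E,\qquad\|\nabla^pu_0\|_{B_1}\le C(F+\beta E).$$

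In the half-space, such a $w$ is smooth up to the boundary, and $\nabla^pw(0)$ is a multiple of $\nabla^px_n^p$. The quantity $D(0,\theta)$ formed with $w$ is then at most $C_1\theta\|\nabla^pw\|_{B_1}$, with $C_1$ independent of $\theta\le1/2$.

Fix $\theta\le1/120$ with $2C_1\theta\le\theta^{1/2}/2$. As $\delta\to0$, the domains converge to the half-space. By Lemma 2.3, the same bound with $2C_1$ in place of $C_1$ therefore holds in $\Omega$ for all sufficiently small $\delta$. Since $u=\lambda\Psi+w+u_0$, (3.7) follows from (3.10).

*Step 3: proof of (3.8).* The function $\Gamma=x_n^p|x|^{-n}$ is the Kelvin transform of $x_n^p$, so $\Delta^p\Gamma=0$ away from the origin. Fix $\chi\in C_c^\infty(B_1)$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$. Put $\chi_t=\chi(\cdot/t)$ and define

$$A(0,t)=\frac1{c_0}\int u\,(-\Delta)^p\big((1-\chi_t)\Gamma\big),\qquad c_0=\int_{\{x_n>0\}}x_n^p\,(-\Delta)^p\big((1-\chi)\Gamma\big).$$

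The first integrand is supported in $B_t$, and $A$ scales in the same way as $E$.

We need $c_0>0$. The function $g(t)=\int((1-\chi)\Gamma)(x',t)\,dx'$ is smooth and is $O(t^p)$ at $0$. For $t\ge1$ it equals $c_1t^{p-1}$, where $c_1=\int(1+|x'|^2)^{-n/2}dx'$. Tangential derivatives integrate to zero, so

$$c_0=(-1)^p\int_0^\infty t^pg^{(2p)}dt=p!\int_0^\infty g^{(p)}dt=p!\,(p-1)!\,c_1>0.$$

On $(B_1\setminus\Omega)\cap\{x_n>0\}$ we have $x_n\le C\beta$. Using (P1) for $\tilde u$, and (3.10), we obtain

$$|A-\lambda|\le C\|u-\lambda x_n^p\|_{B_1\cap\{x_n>0\}}\le C(D+\beta E).\tag{3.11}$$

Since $|\lambda|\le CE$ and $E\le C|\lambda|+D$, this proves (3.8) for small $\delta$.

*Step 4: proof of (3.9).* Let $\zeta=(\chi-\chi_\theta)|x|^{-n}$. This function is smooth and nonnegative, and

$$c_0\big(A(0,\theta)-A\big)=a(u,\zeta x_n^p).$$

Recall that $a$ integrates over $\Omega$ only. Since $\zeta\Psi\in H_0^p(\Omega\cap B_1)$, we have $a(x_n^p,\zeta\Psi)=0$. Thus

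$$a(u,\zeta x_n^p)=a(u,\zeta\Psi)+a\big(u-\lambda x_n^p,\ \zeta(x_n^p-\Psi)\big)+\lambda\,a(x_n^p,\zeta x_n^p).$$

The first term is $O(F)$ by (P3), and the second is $O(\beta D)$ by (3.10). For the third, integration in $x_n$ gives

$$a(x_n^p,\zeta x_n^p)=-p!\int\partial_n^{p-1}(\zeta x_n^p)\big(x',\varphi(x')\big)\,dx'=-(p!)^2\int\zeta(x',0)\varphi(x')\,dx'+O(\beta^2).$$

Set $b=(p!)^2c_0^{-1}\int\zeta(x',0)\varphi(x')\,dx'$. Then $0\le b\le C\beta\le1$. Since $\zeta\ge1$ for $1/4\le|x|\le1/2$, (3.5) gives

$$b\ge c\,m(1/4)\ge c\,m(30\theta)\ge c\,\beta(0,\theta).$$

Finally, by (3.11), replacing $b\lambda$ with $bA$ costs at most $C(\beta D+\beta^2E)$. ∎

**Theorem 3.9.** *Property (H2) holds.*

*Proof.* Let $u\in H_0^p(\Omega)$ solve (2.1)–(2.2). Put $r_j=\theta^j$ for $j\in\mathbb Z$, and let the subscript $j$ denote evaluation at $(x,r_j)$. We have $\beta_{j+1}\le\beta_j$ and $E_{j+1}\le CE_j$. Also $E_j\le r_j^{-n/2}|u|_p$, which decays geometrically as $j\to-\infty$. Squaring (3.7) gives

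$$D_{j+1}^2\le\tfrac12\theta D_j^2+C(\beta_j^2E_j^2+F_j^2).\tag{3.12}$$

*Step 1: summation over scales.* Let $x\in\operatorname{supp}\kappa$, so that every $\beta_j$ is positive by (3.6). We claim that

$$\sum_j\beta_jE_j^2\le CU,\qquad U:=\sum_jF_j^2/\beta_j.\tag{3.13}$$

Fix $J$, and consider the convergent sums $S=\sum_{j\le J}\beta_jE_j^2$ and $T=\sum_{j\le J}\beta_jD_j^2$. By (3.12), $T\le C(U+\delta^2S)$.

Write (3.9) as $A_{j+1}=(1-b_j)A_j+R_j$. Then

$$\sum_{j\le J}R_j^2/\beta_j\le C(U+T+\delta^2S)\le C(U+\delta^2S).$$

Squaring the recursion and using (3.8) gives

$$c\,\beta_{j+1}A_j^2\le A_j^2-A_{j+1}^2+CE_j|R_j|+R_j^2.$$

Sum over $j\le J$. The differences telescope, with $A_j\to0$ as $j\to-\infty$, and the Cauchy–Schwarz inequality yields

$$\sum_{j\le J}\beta_{j+1}A_j^2\le C\big(S^{1/2}U^{1/2}+U+\delta S\big).$$

On the other hand, by (3.8),

$$S\le\sum_{j\le J}\beta_{j+1}E_{j+1}^2\le C\sum_{j\le J}\beta_{j+1}E_j^2\le C\sum_{j\le J}\beta_{j+1}A_j^2+CT.$$

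For small $\delta$ these inequalities give $S\le CU$. Letting $J\to\infty$ proves (3.13).

*Step 2: integration against curvature.* Since the radii are geometric,

$$\sum_jr_j^{-2}\int_{\{\rho<r_j\}}\rho^2|G|^2\le C\|G\|_\Omega^2.\tag{3.14}$$

For any $y$ and any $x\in\partial\Omega\cap B_r(y)$, (3.6) gives $r^{n-2}\beta(x,r)\ge c\,\kappa(B_r(y))$. Therefore

$$\int_{B_r(y)}\frac{d\kappa(x)}{\beta(x,r)}\le Cr^{n-2}.$$

By Fubini's theorem and (3.14), $\int U\,d\kappa\le C\|G\|^2_\Omega$. In the same way, with $ds$ the surface measure,

$$\sum_j\int_{\partial\Omega}r_j^{-1}F_j^2\,ds\le C\|G\|^2_\Omega.$$

For boundary points with $|x-y|<40r_j$, we have $\beta_j(x)\le\beta_{j-1}(y)$ and $E_j(x)\le CE_{j-1}(y)$. Bounding one factor $\beta_j$ by (3.6), we get

$$\int_{\partial\Omega}r_j^{-1}\beta_j^2E_j^2\,ds\le Cr_j^{1-n}\iint_{|x-y|<40r_j}\beta_j(x)E_j(x)^2\,ds(x)\,d\kappa(y)\le C\int\beta_{j-1}E_{j-1}^2\,d\kappa.$$

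By (3.13), the sum of these integrals over $j$ is at most $C\|G\|^2_\Omega$.

Now divide (3.12) by $r_{j+1}$, sum over $j\le J$, absorb the first term on the right, and let $J\to\infty$. Integrating over $\partial\Omega$ gives

$$\sum_j\int_{\partial\Omega}r_j^{-1}D_j^2\,ds\le C\sum_j\int_{\partial\Omega}r_j^{-1}(\beta_j^2E_j^2+F_j^2)\,ds\le C\|G\|^2_\Omega.\tag{3.15}$$

*Step 3: conclusion.* Cover the layer $\Omega_j=\{\theta r_j/4<\rho\le r_j/4\}$ by balls $B_t(y_i)$, where $t=\theta r_j/16$ and the $y_i$ form a maximal $t$-separated subset of $\Omega_j$.

For every boundary point $x$ with $|x-y_i|<r_j/2$, we have $B_{2t}(y_i)\subset\Omega\cap B_{r_j}(x)$. These points form a set of surface measure at least $cr_j^{n-1}$, and each $x$ occurs for boundedly many $i$. Apply (P4) in $B_{2t}(y_i)$ with the polynomial defining $D_j(x)$, average over $x$, and sum over $i$. This gives

$$\|\nabla^{p+1}u\|^2_{\Omega_j}\le C\int_{\partial\Omega}r_j^{-1}D_j^2\,ds+C\int_{\{\theta r_j/8<\rho<r_j/2\}}|G|^2.$$

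Summing over $j$ and using (3.15) proves (H2). ∎

By Theorem 3.4, the proof of **Theorem 2.1** is complete.

### 3.4. Exterior balls, $L^q$ estimates and the triharmonic problem

We first record another consequence of Lemma 3.8. We decrease $\delta(p,n)$ if necessary, and use this value in the definition of flat balls.

**Lemma 3.10.** *In the setting of Lemma 3.8, with $r_j=\theta^jR$, we have $\sup_{j\ge0}E_j\le CQ$, where $Q=E_0+\sum_{j\ge0}F_j$.*

*Proof.* Let $S=\sum_{j=0}^J\beta_jE_j$. By (3.7), $\sum_{j=0}^J\beta_jD_j\le C(Q+\delta S)$. Taking absolute values in (3.9) and summing gives

$$|A_{J+1}|+c\sum_{j=0}^J\beta_{j+1}|A_j|\le C(Q+\delta S).$$

By (3.8), it follows that

$$S\le E_0+C\sum_{j=0}^J\beta_{j+1}(|A_j|+D_j)\le C(Q+\delta S).$$

Hence $S\le CQ$, and $|A_j|\le CQ$ for all $j$. Now (3.7) and (3.8) give $D_{j+1}\le\frac12D_j+CQ$, and the assertion follows from (3.8). ∎

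*Proof of Theorem 2.2(a).* Near a boundary point, taken as the origin, $\Omega$ lies above an $L$-Lipschitz graph. Let $B_R(x+R\nu_x)$, with $|\nu_x|=1$, be an exterior ball at a nearby boundary point $x$. It misses the interior cone at $x$, so $-\nu_x\cdot e_n\ge c_L:=(1+L^2)^{-1/2}$. It therefore contains $x-te_n$ for $0<t<2c_LR$. For $|x|<\varepsilon$ with $\varepsilon$ small, it also contains the fixed point $y=-c_LRe_n$.

Let $\tilde\Omega$ be the interior of the complement of the union of these balls. It contains $\Omega$ and coincides with $\Omega$ near the origin. Inversion about $y$ maps the complement of each ball, together with $\infty$, onto a closed ball. It thus maps $\tilde\Omega\cup\{\infty\}$ onto a bounded convex domain.

Let $\eta$ be a cutoff supported near the origin. As in Step 2 of Theorem 3.4, $\Delta^p(\eta u)$ lies in $H^{1-p}(\tilde\Omega)$, with norm at most $C(p,\Omega)\|f\|_{1-p}$. In coordinates centered at $y$, the Kelvin transform $v^*(x)=|x|^{2p-n}v(x/|x|^2)$ satisfies

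$$\Delta^pv^*(x)=|x|^{-2p-n}(\Delta^pv)(x/|x|^2).$$

Theorem 2.1 applied to $(\eta u)^*$ therefore bounds $\eta u$ in $H^{p+1}(\Omega)$. A finite covering of $\partial\Omega$ and (P4) complete the proof. ∎

*Proof of Theorem 2.2(b).* Put $\gamma'=\min(\gamma,n)$. Since $n\le4$ and $\gamma>2$, we have $\gamma'>n-2$. We claim that

$$\|\nabla^pw\|^2_{B_r(x)}\le C(r/R)^{\gamma'}\|\nabla^pw\|^2_{B_{2R}(x)}\qquad\forall\, r\le R,\ \ w\in\mathcal H(\Omega,B_{2R}(x)).\tag{3.16}$$

Let $x\in\partial\Omega$. If $r\ge\ell(x)/2$, then $\ell\le3r$ on $B_r(x)$, and (3.16) follows from Lemma 3.3. For smaller $r$, we also apply Lemma 3.10 in the flat ball of radius $\min(R,\ell(x)/2)$. Other centers are treated by using a nearest boundary point and the interior estimates.

By (3.16) and Morrey's lemma, $\nabla^{p-1}w$ is Hölder continuous with exponent $\alpha=(\gamma'-n+2)/2>0$, with a scale-invariant bound.

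By Theorem 2.1, the map $T:G\mapsto\mathbf 1_\Omega\nabla^{p+1}u$ is bounded on $L^2(\mathbb R^n)$. Let $G$ have mean zero and support in $B_r(y)$, and let $R\ge16r$. Take a tensor field $H$ of unit $L^2$ norm that vanishes in $B_{R/2}(y)$, and define $w\in H_0^p(\Omega)$ by $a(w,v)=\int H:\nabla^pv$. Then $|w|_p\le1$ and $w\in\mathcal H(\Omega,B_{R/2}(y))$. Hence

$$\Big|\int H:\nabla^pu\Big|=\Big|\int G:\big(\nabla^{p-1}w-\nabla^{p-1}w(y)\big)\Big|\le C(r/R)^\alpha R^{1-n/2}\|G\|_{L^1}.$$

This bounds the $L^2$ norm of $\nabla^pu$ outside $B_{R/2}(y)$.

With Theorem 2.1 in place of (H2), the proof of (3.3) applies to every ball. Covering $B_{2R}(y)\setminus B_R(y)$ by balls of radius $R/8$, we obtain

$$\|TG\|_{L^1(B_{2R}(y)\setminus B_R(y))}\le C(r/R)^\alpha\|G\|_{L^1}.$$

Summing over dyadic $R$ shows that the $L^1$ norm of $TG$ outside $B_{16r}(y)$ is at most $C\|G\|_{L^1}$. By the Calderón–Zygmund decomposition, $T$ is of weak type $(1,1)$. Marcinkiewicz interpolation gives the result. ∎

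*Proof of Theorem 2.2(c).* Let $p=3$ and $n\le4$. Apply Lemma 3.6 with $\alpha=d/2$, using Lemma 3.5(b) for $d=2$ and Lemma 3.5(c) for $d=3,4$. It shows that the tangent cone at every singular point has the Liouville property of some order greater than $n$.

We claim that there is $t_*>0$ such that every convex $\Omega$ with $0\in\partial\Omega$ satisfies one of the following:

1. The ball $B_{t_*}$ is flat.
2. For some $t\in[t_*,1/2]$, we have $t^{-n/2}\|\nabla^3w\|_{B_t}\le\frac12\|\nabla^3w\|_{B_1}$ for all $w\in\mathcal H(\Omega,B_1)$.

Otherwise, take $\Omega_i\to\Omega$ for which both alternatives fail with $t_*=1/i$. By (S), either $\Omega$ is empty or $0$ is a singular boundary point of $\Omega$. In both cases the second alternative holds on $\Omega$ for some $t$, with $1/4$ in place of $1/2$. This is trivial in the first case and follows from Lemma 3.1 in the second. By (P1) and Lemma 2.3, it then holds on $\Omega_i$ with $1/2$ for large $i$, a contradiction.

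Normalize $\operatorname{diam}\Omega=\|G\|_{L^q}=1$, fix $x\in\partial\Omega$, and define $E$ and $F$ as in Section 3.3. Then $E(x,1)\le C$ and $F(x,r)\le Cr^{1-n/q}$. Start from $R_0=1$. As long as the second alternative holds at scale $R_i$, (P3) gives a radius $R_{i+1}\in[t_*R_i,R_i/2]$ with

$$E(x,R_{i+1})\le\tfrac12E(x,R_i)+CF(x,R_i).$$

If the first alternative occurs, Lemma 3.10 controls all smaller scales. In either case, $E(x,r)\le C(q)$ for all $r>0$.

Finally, let $y\in\Omega$, and let $x$ be a nearest boundary point. The interior $W^{4,q}$ estimate in $B_{\rho(y)}(y)$ gives

$$|\nabla^3u(y)|\le C(q)\big(E(x,2\rho(y))+\rho(y)^{1-n/q}\big)\le C(q).\qquad∎$$

## 4. Convergence analysis

### 4.1. Assumptions on the discretization

Let $\Omega$ be a convex polytope, $\Omega_h$ a polytopal mesh of size $h$, and $V_h\subset H_0^p(\Omega)$ a finite-dimensional space. In this section $r\ge p$ denotes the polynomial degree. Set $a^K(u,v)=\int_K\nabla^pu:\nabla^pv$ and $|v|^2_{p,h}=\sum_Ka^K(v,v)$. The discrete solution $u_h\in V_h$ satisfies

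$$a_h(u_h,v_h):=\sum_{K\in\Omega_h}a_h^K(u_h,v_h)=\langle f_h,v_h\rangle\qquad\forall v_h\in V_h.$$

We make the usual assumptions; see [4, 8] for the construction of such spaces on shape-regular meshes.

**(V1)** Each local space contains $\mathbb P_r(K)$. The form $a_h^K$ is symmetric, agrees with $a^K$ when one argument is in $\mathbb P_r(K)$, and satisfies $\alpha_*a^K(v,v)\le a_h^K(v,v)\le\alpha^*a^K(v,v)$ with fixed $\alpha_*,\alpha^*>0$.

**(V2)** For integers $p+1\le s\le r+1$ and $v\in H^s(\Omega)\cap H_0^p(\Omega)$, there are $v_I\in V_h$ and a piecewise polynomial $v_\pi$ of degree at most $r$ with $|v-v_I|_p+|v-v_\pi|_{p,h}\le Ch^{s-p}|v|_s$.

Constants may now depend on those in (V1)–(V2) and on $\operatorname{diam}\Omega$. The load error is

$$\eta_h=\sup_{0\neq v_h\in V_h}\langle f-f_h,v_h\rangle/|v_h|_p.$$

### 4.2. Convergence in the energy norm

Under (V1), the abstract estimate [4, Theorem 3.1] reads

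$$|u-u_h|_p\le C\big(|u-u_I|_p+|u-u_\pi|_{p,h}+\eta_h\big).$$

If $u\in H^s(\Omega)$ with $s$ as in (V2), it follows that

$$|u-u_h|_p\le C\big(h^{s-p}|u|_s+\eta_h\big).\tag{4.1}$$

By Theorem 2.1, the choice $s=p+1$ is available for every $f\in H^{1-p}(\Omega)$.

### 4.3. Convergence in the $H^{p-1}$ norm

**Theorem 4.1.** *Assume (V1)–(V2), and let $u\in H^s(\Omega)$ for an integer $p+1\le s\le r+1$. Then*

$$|u-u_h|_{p-1}\le C\big(h^{s-p+1}|u|_s+\eta_h\big).$$

*In particular, for every $f\in H^{1-p}(\Omega)$,*

$$h|u-u_h|_p+|u-u_h|_{p-1}\le C\big(h^2\|f\|_{1-p}+\eta_h\big).$$

*Proof.* Let $e=u-u_h$, and define $\psi\in H_0^p(\Omega)$ by $a(\psi,v)=\int_\Omega\nabla^{p-1}e:\nabla^{p-1}v$. Theorem 2.1 gives $|\psi|_{p+1}\le C|e|_{p-1}$. The energy estimate and (V2) give $|\psi_I|_p\le C|e|_{p-1}$.

By the continuous and discrete equations and polynomial consistency,

$$|e|^2_{p-1}=a(e,\psi-\psi_I)+\langle f-f_h,\psi_I\rangle+\sum_K(a_h^K-a^K)(u_h-u_\pi,\ \psi_I-\psi_\pi).$$

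By (V1) and (V2), the right side is at most

$$C\big(h|e|_p+h|u-u_\pi|_{p,h}+\eta_h\big)|e|_{p-1}.$$

The first assertion follows from (4.1). The second follows by taking $s=p+1$ and applying Theorem 2.1 to $u$. ∎

For the method of [4], one has $r\ge2p-1$ and $\eta_h\le Ch^{r+1}|f|_{r-p+1}$ [4, Lemma 4.1]. For smooth solutions, Theorem 4.1 then gives the optimal rate $h^{r-p+2}$ in $H^{p-1}$ on every convex polygon.

## 5. Conclusions

On convex domains, the polyharmonic Dirichlet problem gains one full derivative over the energy space, in every order and dimension and with a constant independent of the domain. No larger gain holds on all convex polygons. This determines the regularity that a duality argument can draw from convexity alone, and it is enough for optimal convergence of conforming virtual elements in $H^{p-1}$.

We have not proved optimal rates in norms weaker than $H^{p-1}$. By Remark 3.7, they cannot be obtained from a stronger Sobolev shift valid on all convex polygons. The pointwise bound for $\nabla^pu$ is proved here only for $p=3$ and $n\le4$. Its proof applies to any other pair $(p,n)$ for which $P(z)$ is injective in $0\le\operatorname{Re}z\le d/2$ for all pointed convex cones of dimension $2\le d\le n$.
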